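\documentclass[journal,draftclsnofoot,onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{cite}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eqdef}{\triangleq}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\Prx}{\operatorname{Pr}^{*}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
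\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{Edit-Correcting Codes with Redundancy a Constant Factor Below the Gilbert--Varshamov Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Binary codes correcting a fixed number $t$ of insertions, deletions,
  and substitutions are considered, both for a single sequence and for
  the unordered sets of sequences used in DNA storage. For length $n$,
  the optimal redundancy was known to lie between $t\log n$ and
  $(2t-1)\log n$, up to lower-order terms. It is shown that redundancy
  $(2-c)t\log n$ suffices, where $c>0$ is an absolute constant. Hence,
  the Gilbert--Varshamov redundancy $2t\log n$ is not optimal even to
  first order in $t$. An analogous bound is proved for codes over
  sets. Both follow from an existence theorem for codes in Cartesian
  powers of $3$-colorable graphs.
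\end{abstract}

\section{Introduction}

\IEEEPARstart{W}{hen} a DNA strand is synthesized and later sequenced,
symbols may be inserted, deleted, or substituted. We refer to each of
these errors as an \emph{edit}. Since the three kinds occur together,
a basic question in DNA-based storage is how much redundancy is needed
to correct $t$ edits. It may be asked for one long sequence, or for a
set of short sequences stored without any order.

For one binary sequence of length $n$, and fixed $t$, the question
goes back to Levenshtein~\cite{Lev66}. Sphere packing shows that
$t\log n-O(1)$ redundant bits are necessary, and the greedy
Gilbert--Varshamov argument shows that $2t\log n+O(1)$ are
sufficient. The lower bound is attained when $t=1$. For larger $t$, a
long line of work, including~\cite{BGZ18,SGB20,GH21,BWHV26,GSY26}, has
led to efficient codes that meet the Gilbert--Varshamov bound. The
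existence bound itself has moved very little. For deletions, the code
size was increased by a logarithmic factor in~\cite{ABGHK24}. Recently,
En Gad~\cite{EnGad26} obtained the first improvement of the leading
coefficient, from $2t$ to $2t-1$. This leaves open whether the optimal
coefficient is $(2-o(1))t$ as $t$ grows.

The same factor of two appears in \emph{coding over sets}. This model
was introduced in~\cite{Lenz20}, and a version in which the total
number of errors is bounded was studied in~\cite{SRB21,SRB23}. Wei and
Schwartz~\cite{WeiSch20} determined the optimal redundancy, up to
lower-order terms, when an erroneous sequence may change arbitrarily.
When each of $t$ erroneous sequences suffers a bounded number of
errors, the lower and upper bounds in~\cite[Table~I]{WeiSch20} are a
factor of about two apart.

In this paper, we show that for edit errors the Gilbert--Varshamov
redundancy can be reduced by a constant factor, independent of $t$. We
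prove the following:
\begin{enumerate}
\item There is an absolute constant $c>0$ such that, for every $t$ and
  all large $n$, some binary code of length $n$ corrects $t$ edits
  with redundancy at most $(2-c)t\log n$
  (Theorem~\ref{thm:edit}). These codes are larger than the
  Gilbert--Varshamov guarantee by a factor of $n^{\Omega(t)}$, compared
  with the factor $n^{1-o(1)}$ in~\cite{EnGad26}.
\item For large $t$, and for sets of $M=2^{\beta L}$ sequences of
  length $L$ with $\beta<1/2$, redundancy $(2-c)t\log M$ suffices to
  correct $t$ edits distributed arbitrarily among the sequences
  (Theorem~\ref{thm:sets}).
\item A saving of the same kind holds in the Cartesian power $G^n$ of
  \emph{every} $3$-colorable graph $G$ of degree $n^{o(1)}$, with a
  constant that does not depend on $G$ (Theorem~\ref{thm:product}).
\end{enumerate}
Table~\ref{tab:summary} compares these bounds with the earlier ones.
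Our results are existential, and they do not close the gap to the
sphere-packing bound. We have not optimized the constants. The value
of $c$ given by the proof is below $10^{-100}$, so the improvement
over~\cite{EnGad26} concerns large $t$.

Our codes are random unions of clusters, each carrying its own
algebraic code. Several ingredients are borrowed. The clusters are
drawn by correlated sampling~\cite{Broder97,KleTar02,Hol09}, and
discarding the points near other clusters is familiar from
low-diameter graph decompositions~\cite{LinSak93}. Protecting the
characteristic vector of a set by a binary code is done
in~\cite{Lenz20,WeiSch20}; we use Goppa codes~\cite{Goppa70} for this.
Cutting a sequence at marker substrings is used
in~\cite{Manber94,BGZ18}, and describing a repeat-free sequence by its
substrings is used in~\cite{EnGad26}. To our knowledge, the use of
nested random clusters to reduce the redundancy is new.

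Section~\ref{sec:prelim} defines the channels and develops two
tools. Section~\ref{sec:products} treats products of graphs and
contains the main argument. Sections~\ref{sec:edit}
and~\ref{sec:sets} derive the results for sequences and for sets,
respectively.

\begin{table*}
  \centering
  \caption{Bounds on the optimal redundancy for large fixed $t$,
    without lower-order terms. Here $c>0$ is an absolute constant, and
    in the second row $M=2^{\beta L}$ with $\beta<1/2$.}
  \label{tab:summary}
  {\small\renewcommand{\arraystretch}{1.5}
  \begin{tabular}{ccccccc}
    \hline\hline
    Channel & Lower bound & Ref. & Previous upper bound & Ref. & New upper bound & Ref.\\
    \hline
    $t$ edits in a sequence & $t\log n$ & \cite{Lev66} & $(2t-1)\log n$ & \cite{EnGad26} & $(2-c)t\log n$ & Thm.~\ref{thm:edit}\\
    $t$ edits in a set & $t\log M$ & \cite[Thm.~7]{Lenz20} & $2t\log M$ & greedy & $(2-c)t\log M$ & Thm.~\ref{thm:sets}\\
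    \hline\hline
  \end{tabular}}
\end{table*}

\section{Preliminaries}
\label{sec:prelim}

Logarithms are in base $2$. We write $\vx[i,j]$ for the substring of
$\vx$ in positions $i$ to $j$. Subsets of a finite set are identified
with binary vectors, so $w_1+w_2$ is the symmetric difference of $w_1$
and $w_2$. Graphs are finite and connected, and $d$ denotes graph
distance. The number of errors $t$ is fixed and $n\to\infty$. The
estimates hidden in $O(\cdot)$ and $o(\cdot)$ may depend on $t$, but
they are uniform in the points and graphs under consideration.

\subsection{The Edit Channel and the DNA Storage Channel}

The \emph{edit distance} $d_E(\vx,\vy)$ is the least number of edits
that turn $\vx$ into $\vy$. A code $\cC\subseteq\{0,1\}^n$ is
\emph{$t$-edit-correcting} if any two of its codewords are at edit
distance more than $2t$. Its \emph{redundancy} is $n-\log\abs{\cC}$.

The \emph{edit graph} $E_m$ has as vertices the binary sequences of
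length at most $m$, two of them being adjacent if they differ by one
edit. Its maximum degree is $O(m)$. If two sequences have length at
most $m-j$ and edit distance at most $j$, then their distance in $E_m$
equals their edit distance. An edit changes the number of ones minus
the number of zeros by $\pm1$ or $\pm2$. Reducing this quantity modulo
$3$ shows that $E_m$ is $3$-colorable.

In DNA storage, a codeword is a member of $\cX_M^L$, the family of
$M$-element subsets of $\{0,1\}^L$. We take $M=2^{\beta L}$ with
$\beta$ constant. The channel applies at most $t$ edits in total to the
sequences of the codeword, and outputs the set of resulting
sequences. A code $\cS\subseteq\cX_M^L$ \emph{corrects $t$ edits} if no
two codewords have a common output. Its redundancy is
$\log\binom{2^L}{M}-\log\abs{\cS}$. In the notation
of~\cite{Lenz20,WeiSch20}, such a code is in particular
$(0,t,1)_{\bL}$-correcting.

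\subsection{Sieves}

A \emph{space} is a finite set $X$ in which certain unordered pairs of
distinct points are said to \emph{conflict}. A \emph{code} in $X$ is a
subset containing no conflicting pair. Let $N[x]$ consist of $x$ and
the points that conflict with it. We say $x$ is \emph{isolated} in a
set $\cR$ if $\cR\cap N[x]=\{x\}$. A \emph{$p$-sieve} is a random set
$\cR\subseteq X$ such that, for every $x\in X$,
\[\Pr[x\in\cR]\leq p \qquad\text{and}\qquad
\Pr[x\text{ is isolated in }\cR]\geq(1-o(1))p.\]

\begin{lemma}\label{lem:basic}
  The following hold.
  \begin{enumerate}
  \item If $X$ has a $p$-sieve, then it has a code of size at least
    $(1-o(1))p\abs{X}$, and it has a $p'$-sieve for every $p'\leq p$.
  \item If $X$ has a $p$-sieve, and some injection $X'\to X$ maps
    conflicting pairs to conflicting pairs, then $X'$ has a $p$-sieve.
  \item Let $f$ map $X$ to a set of size $m$. If $X$ has a $p$-sieve
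    when only the conflicts with $f(x)=f(y)$ are retained, then $X$
    has a $(p/m)$-sieve.
  \end{enumerate}
\end{lemma}

\begin{IEEEproof}
  For 1), the isolated points form a code. To lower the density, keep
  $\cR$ with probability $p'/p$ and replace it by $\varnothing$
  otherwise. For 2), take the preimage of $\cR$. For 3), intersect
  $\cR$ with the fiber of $f$ over an independent uniform value.
\end{IEEEproof}

The next lemma combines many random sets into one. We call the
elements of its index set $\Omega$ \emph{centers}.

\begin{lemma}\label{lem:union}
  Let $\Omega$ be finite, let $0<\pi\leq1$, and let $K(\omega|x)\geq0$
  satisfy $\sum_{\omega\in\Omega}K(\omega|x)\leq1$ for all $x\in X$.
  Let $\cR_\omega\subseteq X$ be random sets with
  $\Pr[x\in\cR_\omega]\leq p$ for all $x$ and $\omega$, and let
  $U_\omega$ be uniform in $[0,1]$, all of these being independent.
  Say that $\omega$ \emph{contributes} $x$ if $x\in\cR_\omega$ and
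  $U_\omega<\pi K(\omega|x)$, and let $\cR$ be the set of contributed
  points. Then $\Pr[x\in\cR]\leq\pi p$, and
  \begin{equation}\label{eq:union}
    \Pr[x\text{ is isolated in }\cR]\geq
    \pi\sum_{\omega}K(\omega|x)\Pr[x\text{ is isolated in }\cR_\omega]
    -\pi p\Pr[\cR\cap N[x]\neq\varnothing].
  \end{equation}
  Moreover, for every $\cP\subseteq N[x]\times\Omega$,
  \begin{equation}\label{eq:split}
    \Pr[\cR\cap N[x]\neq\varnothing]\leq
    \pi\sum_{\omega}\max_{y:(y,\omega)\in\cP}K(\omega|y)
    +\pi p\sum_{(y,\omega)\in(N[x]\times\Omega)\setminus\cP}K(\omega|y),
  \end{equation}
  where an empty maximum is zero.
\end{lemma}

\begin{IEEEproof}
  A center $\omega$ contributes $y$ with probability at most
  $\pi pK(\omega|y)$. This gives the first claim and the second term
  of~\eqref{eq:split}. If $\omega$ contributes some $y$ with
  $(y,\omega)\in\cP$, then $U_\omega$ is below $\pi$ times the maximum
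  in~\eqref{eq:split}. This gives the first term.

  For~\eqref{eq:union}, consider the event that
  $U_\omega<\pi K(\omega|x)$, that $x$ is isolated in $\cR_\omega$, and
  that no other center contributes a point of $N[x]$. These three
  conditions are independent, and the last fails with probability at
  most $\Pr[\cR\cap N[x]\neq\varnothing]$. The events for different
  $\omega$ are disjoint, and each makes $x$ isolated in $\cR$. Summing
  over $\omega$ proves~\eqref{eq:union}.
\end{IEEEproof}

The first term of~\eqref{eq:split} is the source of our gain over the
greedy argument. It charges each center once, however many points of
$N[x]$ that center contributes.

\subsection{Some Useful Codes}

Let $T$ be a finite set, and let $Q\geq\max\{4,\abs{T}+t\}$ be a power
of two. Choose distinct elements $\alpha_v$, $v\in T$, and
$z_1,\ldots,z_t$ of $\F_Q$ uniformly at random. We call all of them
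\emph{locators}. For $w\subseteq T$, the Goppa syndromes of $w$ are
\[s_j(w)\eqdef\sum_{v\in w}\frac{1}{z_j-\alpha_v},\qquad 1\leq j\leq t.\]
We protect two sets at once, letting them share their last checks. Fix
$\lambda\in\F_Q\setminus\F_2$, and for $1\leq r\leq t$ define the
additive map
\[H_r(w_1,w_2)\eqdef\Bigl(\bigl(s_j(w_1)\bigr)_{j\leq r},\
\bigl(s_j(w_2)\bigr)_{j\leq r},\
\bigl(s_j(w_1)+\lambda s_j(w_2)\bigr)_{r<j\leq t}\Bigr)\in\F_Q^{t+r}.\]

\begin{lemma}\label{lem:goppa}
  Let $w,w_1,w_2\subseteq T$ be fixed sets of size at most $4t$.
  \begin{enumerate}
  \item Suppose $w\neq\varnothing$. The event
    $s_1(w)=\dots=s_r(w)=0$ is possible only if $\abs{w}>2r$, and it
    has probability $O(Q^{-r})$.
  \item Suppose that $0<\abs{w_1}\leq2t$, or that $w_1=\varnothing$ and
    $0<\abs{w_2}\leq 2t$. The event $H_r(w_1,w_2)=0$ is possible only
    if $\abs{w_1\cup w_2}>3r$, and it has probability $O(Q^{-t-r})$.
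  \end{enumerate}
\end{lemma}

\begin{IEEEproof}
  1) The size bound is Goppa's~\cite{Goppa70}. The polynomial
  $f(Z)=\prod_{v\in w}(Z-\alpha_v)$ has simple roots, so $f'\neq0$. In
  characteristic two, $f'$ is a square, and thus has at most
  $(\abs{w}-1)/2$ distinct roots. Since $s_j(w)=f'(z_j)/f(z_j)$, we get
  $\abs{w}>2r$.

  It follows that two distinct $r$-subsets of
  $\F_Q\setminus\{z_1,\ldots,z_r\}$ never have the same first $r$
  syndromes. Hence, we have the following fact.
  \begin{itemize}
  \item[$(*)$] Let $w'\subseteq T$ have size $r$. Given
    $z_1,\ldots,z_r$ and the locators of $O(1)$ elements outside $w'$,
    the vector $(s_j(w'))_{j\leq r}$ takes any prescribed value with
    probability $O(Q^{-r})$.
  \end{itemize}
  Applying $(*)$ to an $r$-subset of $w$ completes the proof of 1).

  2) Assume $H_r(w_1,w_2)=0$. If one of $w_1$, $w_2$, $w_1+w_2$ is
  empty, then the other two are equal to a nonempty set of size at most
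  $2t$. As $1$, $\lambda$, and $1+\lambda$ are nonzero, all $t$
  syndromes of this set vanish, contradicting 1). So all three sets are
  nonempty, and by 1) each has size more than $2r$. Their sizes add up
  to $2\abs{w_1\cup w_2}$, which proves the size bound.

  For the probability, we may assume the three sets have size more than
  $2r$. Then at least two of $w_1\setminus w_2$, $w_2\setminus w_1$,
  and $w_1\cap w_2$ have size more than $r$. The first $2r$ equations
  say that these three disjoint sets have the same first $r$
  syndromes. Reveal $z_1,\ldots,z_r$ and the locators of $w_1\cup w_2$,
  except for $r$ locators in each of two large sets. Two applications
  of $(*)$ show that these equations hold with probability
  $O(Q^{-2r})$. Finally, reveal $z_{r+1},\ldots,z_t$ one at a time. Each
  must be a zero of a known nonzero rational function with at most $8t$
  zeros. This contributes a factor of $O(Q^{-(t-r)})$.
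\end{IEEEproof}

\section{Codes in Products of Graphs}
\label{sec:products}

The product $G_1\times\dots\times G_n$ is the space of all words
$\vx=(x_1,\ldots,x_n)$ with $x_i$ a vertex of $G_i$. Two words conflict
if $0<\sum_i d(x_i,y_i)\leq2t$. We call the coordinates \emph{sites},
and write $I(\vx,\vy)\eqdef\{i: x_i\neq y_i\}$. The goal of this section
is the following theorem.

\begin{theorem}\label{thm:product}
  There is an absolute constant $\eta>0$ with the following property.
  Let $t\geq1/\eta$ be fixed, and let $G$ be a $3$-colorable graph of
  maximum degree at most $n^\eta$. Then $G^n$ has an
  $n^{-(2-\eta)t}$-sieve.
\end{theorem}

Throughout the section, $t\geq1/\eta$ and
$\Delta\eqdef\floor{n^\eta}$, and all graphs have maximum degree at most
$2\Delta$. We write $A\lesssim B$ if $A\leq n^{C\eta t}B$ for all large
$n$, where $C$ is an absolute constant that does not depend on $\eta$
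or $t$. Thus $\lesssim$ absorbs factors that are $O(1)$, as well as
fixed powers of $n$ and of $\Delta^t$. The constant $\eta$ is chosen
last, sufficiently small with respect to the finitely many other
absolute constants in the proof. In particular, each estimate below of
the form $A\lesssim n^{-at}$, with $a$ at least a positive absolute
constant, gives $A=o(1)$.

Two graphs play a special role. Both are complete tripartite, with
parts $\{h\}$, $A$, and $B$. The \emph{cone} has
$\abs{A}=\abs{B}=\Delta$, and the \emph{book} has $\abs{A}=1$ and
$\abs{B}=\Delta$. We call $h$ the \emph{hub}.

The proof applies Lemma~\ref{lem:union} three times. The first
application confines each site to the neighborhood of a known vertex,
and so replaces $G$ by a cone. The second turns some of the cones into
books. It cannot remove all of them, because a cone is the neighborhood
of its own hub, but it makes conflicts that use many $A$--$B$ edges of
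the remaining cones rare. The third chooses, for each center, a
description of the words by two binary vectors, to which
Lemma~\ref{lem:goppa} applies. We present these steps in reverse order,
after a computation that they share.

\subsection{Random Centers}

Let $X=G_1\times\dots\times G_n$, and let $0<\theta\leq1/2$ be an
absolute constant. A \emph{$\theta$-depth} on $X$ is a family of
functions $\phi_i$, on ordered pairs of vertices of $G_i$, such that
\[\phi_i(u,u)=0,\qquad \phi_i(u,v)\geq\theta d(u,v),\qquad
\phi_i(u,v)\leq\phi_i(u,v')+2d(v,v').\]
The last condition holds automatically if all values lie in $[0,2]$. We
think of $\phi_i(u,v)$ as the depth of $v$ as seen from the center $u$.
It need not be symmetric.

Put $K_i(u|v)\eqdef n^{-\phi_i(u,v)}$ for $u\neq v$. Then
\begin{equation}\label{eq:offcenter}
  \sum_{u\neq v}K_i(u|v)\leq\sum_{j\geq1}(2\Delta n^{-\theta})^j
  \leq4\Delta n^{-\theta}\leq\frac12.
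\end{equation}
Define $K_i(v|v)$ so that $K_i(\cdot|v)$ is a probability distribution.
For all $u$ and $v$ we have
\begin{equation}\label{eq:kernel}
  \tfrac12 n^{-\phi_i(u,v)}\leq K_i(u|v)\leq n^{-\phi_i(u,v)}.
\end{equation}
The set of centers is $\Omega=X$, and
$K(\omega|\vx)\eqdef\prod_iK_i(\omega_i|x_i)$.

For $\vy\in N[\vx]$ and $\omega\in\Omega$, call a site
$i\in I(\vx,\vy)$ \emph{exceptional} if $d(x_i,y_i)\geq2$ or
$\omega_i\neq y_i$. Define
\[e(\vx,\vy,\omega)\eqdef\sum_{i\text{ exceptional}}d(x_i,y_i),
\qquad
\Lambda(\vx,\vy)\eqdef\sum_{i:\,d(x_i,y_i)=1}\phi_i(y_i,x_i),
\qquad
\Phi(\vx,\vy,\omega)\eqdef\sum_{i\in I(\vx,\vy)}\phi_i(\omega_i,x_i).\]
We omit the arguments when they are clear.

\begin{lemma}\label{lem:centers}
  For every $\vx\in X$, the following hold, where $\vy$ ranges over
  $N[\vx]$ and $\omega$ over $\Omega$.
  \begin{enumerate}
  \item $K(\omega|\vy)\lesssim n^{\Lambda+2e}K(\omega|\vx)$.
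  \item $\sum_{(\vy,\omega):\,e\geq\theta t}K(\omega|\vy)\lesssim
    n^{(2-\theta^2)t}$.
  \item If each $G_i$ is a cone or a book, then
    $\sum_{(\vy,\omega):\,\Phi\geq at}K(\omega|\vx)\lesssim
    n^{(2-a)t}$ for every $a\geq0$.
  \end{enumerate}
\end{lemma}

\begin{IEEEproof}
  1) By~\eqref{eq:kernel}, a site $i\in I$ contributes at most
  $2n^{\phi_i(\omega_i,x_i)-\phi_i(\omega_i,y_i)}$ to the ratio
  $K(\omega|\vy)/K(\omega|\vx)$. The exponent is at most $2d(x_i,y_i)$,
  and it equals $\phi_i(y_i,x_i)$ if $i$ is not exceptional.

  2) The number of $\vy\in N[\vx]$ with $\abs{I}\leq m$ is
  $\lesssim n^m$. Let $e_1$ be the sum of those distances $d(x_i,y_i)$
  that are at least $2$. Then $\abs{I}\leq2t-e_1/2$. For $e\geq\theta t$
  to hold, at least $\theta t-e_1$ sites of $I$ must have
  $\omega_i\neq y_i$. By~\eqref{eq:offcenter}, this has probability
  $\lesssim n^{-\theta(\theta t-e_1)}$ under $K(\cdot|\vy)$. So each of
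  the $O(1)$ values of $e_1$ contributes
  $\lesssim n^{2t-\theta^2t-(1/2-\theta)e_1}\leq n^{(2-\theta^2)t}$.

  3) There are $\lesssim n^{2t}$ choices of $\vy$, and $\lesssim1$
  choices of $(\omega_i)_{i\in I}$. By~\eqref{eq:kernel}, each of the
  latter has probability at most $n^{-\Phi}$ under $K(\cdot|\vx)$.
\end{IEEEproof}

Taking $\cP=\{(\vy,\omega):e<\theta t\}$ in~\eqref{eq:split}, and using
parts 1) and 2), we obtain the following bound. It remains valid if
some of the conflicts of $X$ are discarded.

\begin{corollary}\label{cor:hit}
  Apply Lemma~\ref{lem:union} with the above $\Omega$ and $K$. If
  $\Lambda(\vx,\vy)\leq at$ for all $\vy\in N[\vx]$, then
  \[\Pr[\cR\cap N[\vx]\neq\varnothing]\lesssim
  \pi n^{(a+2\theta)t}+\pi p\,n^{(2-\theta^2)t}.\]
\end{corollary}

\subsection{Products of Books and Cones}

Let each $G_i$ be a book or a cone, with parts $\{h_i\}$, $A_i$, and
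$B_i$. Define
\[\psi_i(v)\eqdef\begin{cases}
2, & \text{if $G_i$ is a cone and $v\neq h_i$,}\\
1, & \text{if $G_i$ is a book and $v\in B_i$,}\\
0, & \text{otherwise.}
\end{cases}\]
Call $\vy\in N[\vx]$ \emph{heavy for $\vx$} if
$\sum_{i\in I(\vx,\vy)}\psi_i(x_i)\geq2.1t$, and let $D(\vx)$ be the
number of such words. The next proposition beats the greedy density,
except that each heavy conflict costs about as much as it would in a
completely random set.

\begin{proposition}\label{prop:inner}
  Let $X$ be a product of $n$ books and cones, and let
  $p=n^{-(2-a)t}$ with $0\leq a\leq10^{-11}$. There is a random set
  $\cR\subseteq X$ such that, for every $\vx\in X$,
  \[\Pr[\vx\in\cR]\leq p\qquad\text{and}\qquad
  \Pr[\vx\text{ is isolated in }\cR]\geq\bigl(1-o(1)-\xi(\vx)\bigr)p,\]
  where $0\leq\xi(\vx)\lesssim pD(\vx)$.
\end{proposition}

\begin{IEEEproof}
  Set
  \[\gamma=10^{-3},\qquad\theta=10^{-5},\qquad\kappa=0.49\gamma,\qquad
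  r=\ceil{(1-\kappa)t},\qquad r_0=\ceil{0.99t}.\]
  The vertices $S_i\eqdef\{h_i\}\cup A_i$ form a star. For $u\neq v$,
  let
  \[\phi_i(u,v)\eqdef\begin{cases}
  \gamma\, d(u,v), & \text{if $u,v\in S_i$,}\\
  \gamma, & \text{if $G_i$ is a cone, $u\in B_i$, and $v\in A_i$,}\\
  2, & \text{if $u,v\in B_i$,}\\
  \theta, & \text{otherwise.}
  \end{cases}\]
  This is a $\theta$-depth. Let $X_\omega$ consist of the words with
  $\phi_i(\omega_i,x_i)<2$ for all $i$. Under $K(\cdot|\vx)$, the
  probability that $\vx\notin X_\omega$ is at most
  $n\Delta n^{-2}=o(1)$.

  \textbf{Step 1: Describing a word by two sets.} Let $T$ be the
  disjoint union of the vertex sets of the $G_i$. For
  $\vx\in X_\omega$, define two subsets of $T$,
  \[P(\vx)\eqdef\{x_i:x_i\in B_i\}\qquad\text{and}\qquad
  F_\omega(\vx)\eqdef\bigcup_{i}F_i(\omega_i,x_i),\]
  where
  \[F_i(u,v)\eqdef\begin{cases}
  \{v\}, & \text{if $\phi_i(u,v)=\gamma$,}\\
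  \{h_i,v\}, & \text{if $\phi_i(u,v)=2\gamma$,}\\
  \{u\}, & \text{if $G_i$ is a book, $u\in B_i$, and $v=h_i$,}\\
  \varnothing, & \text{otherwise.}
  \end{cases}\]
  Note that $P(\vx)$ does not depend on $\omega$, and is defined on all
  of $X$. Also put $\ell_i(v)\eqdef\floor{\phi_i(\omega_i,v)/\gamma}$,
  so that $\ell_i(x_i)\in\{0,1,2\}$, and
  $\ell_\omega(\vx)\eqdef\sum_i\ell_i(x_i)$.

  For every $u$, the map $F_i(u,\cdot)$ embeds the star $S_i$
  isometrically in the Hamming space. Indeed, there are three cases:
  \begin{itemize}
  \item If $u=h_i$, or if $G_i$ is a cone and $u\in B_i$, then
    $h_i\mapsto\varnothing$ and $v\mapsto\{v\}$ for $v\in A_i$.
  \item If $u\in A_i$, then $u\mapsto\varnothing$,
    $h_i\mapsto\{h_i\}$, and $v\mapsto\{h_i,v\}$ for
    $v\in A_i\setminus\{u\}$.
  \item If $G_i$ is a book and $u\in B_i$, then $h_i\mapsto\{u\}$, and
    the vertex of $A_i$ is mapped to $\varnothing$.
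  \end{itemize}

  Let $\vx,\vy\in X_\omega$ conflict, and put $w_1=P(\vx)+P(\vy)$ and
  $w_2=F_\omega(\vx)+F_\omega(\vy)$. A site $i\in I$ contributes at
  most $d(x_i,y_i)$ elements to $w_1$, and at most two to $w_2$. Thus
  $\abs{w_1}\leq2t$ and $\abs{w_2}\leq4t$. If $w_1=\varnothing$, then
  $x_i,y_i\in S_i$ for all $i\in I$, and the isometry gives
  $0<\abs{w_2}\leq2t$. So part 2) of Lemma~\ref{lem:goppa} applies to
  $(w_1,w_2)$. Furthermore,
  \begin{equation}\label{eq:stretch}
    \abs{w_1\cup w_2}\leq2t+\sum_{i\in I}\bigl(\ell_i(x_i)+\ell_i(y_i)\bigr).
  \end{equation}
  To see this, note that in the first two cases above,
  $\abs{F_i(\omega_i,v)}=\ell_i(v)$ for $v\in\{x_i,y_i\}$. In the
  third case, the only element that site $i$ can contribute to either
  set is $\omega_i$, so it contributes at most $1\leq d(x_i,y_i)$ to
  the union.

  \textbf{Step 2: The random set.} Take a power of two $Q$ with
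  $\abs{T}+t\leq Q<2(\abs{T}+t)$, so that $n\leq Q=O(n\Delta)$, and
  choose the locators at random. We divide the checks into two groups:
  \begin{itemize}
  \item The \emph{common label} $g(\vx)$ consists of $s_j(P(\vx))$ for
    $j\leq r_0$, the number of book sites with $x_i\in B_i$, and the
    number of cone sites with $x_i\in B_i$. It lies in a set of size
    $m_0=Q^{r_0}(n+1)^2$.
  \item The \emph{private label} $g_\omega(\vx)$ consists of the other
    $t+r-r_0$ entries of $H_r(P(\vx),F_\omega(\vx))$, together with
    $\ell_\omega(\vx)$. It lies in a set of size
    $m_1=Q^{t+r-r_0}(2n+1)$.
  \end{itemize}
  Choose one value $\sigma$ from the first set, and for each $\omega$ a
  value $\sigma_\omega$ from the second, all uniformly and
  independently. Let
  \[\cR_\omega\eqdef\{\vx\in X_\omega: g(\vx)=\sigma,\
  g_\omega(\vx)=\sigma_\omega\}.\]
  Form $\cR$ as in Lemma~\ref{lem:union}, with
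  \begin{equation}\label{eq:pi}
    \pi\eqdef p\,m_0m_1\lesssim n^{(a-\kappa)t}.
  \end{equation}
  Then $\pi\leq1$, and $\Pr[\vx\in\cR]\leq\pi/(m_0m_1)=p$.

  Fix $\vx$, and let $\Prx$ denote probability conditioned on
  $\sigma=g(\vx)$. This event has probability $1/m_0$ whatever the
  locators are, so their distribution is unchanged. Once the locators
  and $\sigma$ are fixed, the sets $\cR_\omega$ are independent, and
  each contains any given word with probability at most $1/m_1$. We
  apply~\eqref{eq:union} under this conditioning and average over the
  locators. This gives
  \[\frac{\Pr[\vx\text{ is isolated in }\cR]}{p}\geq
  m_1\sum_\omega K(\omega|\vx)\Prx[\vx\text{ is isolated in }\cR_\omega]
  -\Prx[\cR\cap N[\vx]\neq\varnothing].\]
  In Step~3 we show that the first term is at least $1-o(1)$, and in
  Step~4 that the second is at most $o(1)+\xi(\vx)$.

  \textbf{Step 3: Conflicts with the same center.} Let
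  $\vx\in X_\omega$. The event $\sigma_\omega=g_\omega(\vx)$ has
  probability $1/m_1$, again whatever the locators are. Given this
  event, $\vx$ is isolated in $\cR_\omega$ unless some conflicting
  $\vy\in X_\omega$ satisfies $H_r(w_1,w_2)=0$ and
  $\ell_\omega(\vy)=\ell_\omega(\vx)$. For such a word,
  Lemma~\ref{lem:goppa} and~\eqref{eq:stretch} give
  $3r<2t+2\sum_{i\in I}\ell_i(x_i)$. Hence,
  \[\Phi(\vx,\vy,\omega)\geq\gamma\sum_{i\in I}\ell_i(x_i)
  >\frac{\gamma(1-3\kappa)t}{2}>0.499\gamma t.\]
  For each pair $(\vy,\omega)$, the probability that $H_r(w_1,w_2)=0$
  is $O(Q^{-t-r})=O(n^{-(2-\kappa)t})$. By part 3) of
  Lemma~\ref{lem:centers}, the probability that such a $\vy$ exists,
  averaged over $\omega$ with weights $K(\omega|\vx)$, is
  \[\lesssim n^{(2-0.499\gamma)t}\,n^{-(2-\kappa)t}=n^{-0.009\gamma t}.\]
  This is $o(1)$, as required.

  \textbf{Step 4: Conflicts with any center.} We bound the probability,
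  under $\Prx$, that some $\omega$ contributes some $\vy\in N[\vx]$.
  This requires $g(\vy)=g(\vx)$. Let $w=P(\vx)+P(\vy)$. We divide the
  pairs $(\vy,\omega)$ into three classes.

  \emph{Class 1: $w=\varnothing$.} For $i\in I$ we have $x_i\in S_i$,
  so $\phi_i(\omega_i,x_i)\leq2\gamma$ whatever $\omega_i$ is.
  By~\eqref{eq:kernel},
  $K(\omega|\vy)\lesssim n^{4\gamma t}K(\omega|\vx)$. In addition, all
  words in this class share the entries $s_j(P(\vx))$, $r_0<j\leq r$,
  of their private labels. For $\omega$ to contribute any of them,
  $\sigma_\omega$ must match these entries and, independently,
  $U_\omega$ must be below $\max_{\vy}K(\omega|\vy)$. Summing over
  $\omega$, the probability is
  \[\lesssim Q^{r_0-r}n^{4\gamma t}\lesssim n^{(\kappa-0.01+4\gamma)t},\]
  which is $o(1)$.

  \emph{Class 2: $w\neq\varnothing$, and either $e\geq\theta t$ or
    $\vy$ is heavy for $\vx$.} By part 1) of Lemma~\ref{lem:goppa},
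  $g(\vy)=g(\vx)$ has probability $O(Q^{-r_0})$. So $\omega$
  contributes $\vy$ with probability
  \[O(Q^{-r_0})\cdot\frac{\pi K(\omega|\vy)}{m_1}\lesssim pK(\omega|\vy).\]
  By part 2) of Lemma~\ref{lem:centers}, the pairs with $e\geq\theta t$
  give a total of $\lesssim n^{(a-\theta^2)t}$, which is $o(1)$ since
  $a\leq\theta^2/10$. The heavy words give a total of
  $\lesssim pD(\vx)$, and this is $\xi(\vx)$.

  \emph{Class 3: $w\neq\varnothing$, $e<\theta t$, and $\vy$ is not
    heavy for $\vx$.} We may discard the words for which
  $g(\vy)=g(\vx)$ is impossible. Thus the two counts in the common
  label agree, and $\abs{w}>2r_0\geq1.98t$ by Lemma~\ref{lem:goppa}. We
  now bound $\Lambda(\vx,\vy)$.

  Let $k_1$ and $k_2$ be the numbers of book sites and of cone sites,
  respectively, with $x_i\in B_i$ and $y_i\notin B_i$. Since the counts
  agree, these are also the numbers of such sites with $x_i\notin B_i$
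  and $y_i\in B_i$. A site of $I$ with $x_i,y_i\in B_i$ contributes $2$
  to both $\abs{w}$ and $e$. Therefore
  \[k_1+k_2\geq\frac{\abs{w}-e}{2}>0.98t.\]
  Let $k$ be the number of cone sites with $x_i\in A_i$ and
  $y_i\in B_i$, so that $k\leq k_2$. As $\vy$ is not heavy,
  \[2.1t>\sum_{i\in I}\psi_i(x_i)\geq2k+2k_2+k_1>3k+0.98t,\]
  and so $k<0.4t$. The sites of $I$ with $x_i,y_i\in S_i$ contribute
  nothing to $w$, so there are at most $2t-\abs{w}<0.02t$ of them. At a
  site with $d(x_i,y_i)=1$, the value $\phi_i(y_i,x_i)$ is $\gamma$ if
  the site is of one of these last two kinds, and $\theta$ otherwise.
  Hence,
  \[\Lambda+2e\leq0.42\gamma t+2\theta t+2\theta t=0.46\gamma t.\]
  For $\omega$ to contribute a word in this class, $U_\omega$ must be
  below $\pi\max_{\vy}K(\omega|\vy)$. By part 1) of
  Lemma~\ref{lem:centers} and~\eqref{eq:pi}, the total probability is
  $\lesssim\pi n^{0.46\gamma t}\lesssim n^{(a-0.03\gamma)t}$, which is
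  $o(1)$.
\end{IEEEproof}

\begin{remark}
  The construction rests on the inequalities
  $0.46\gamma<\kappa<0.499\gamma$. The algebraic checks cost about
  $\kappa t\log n$ bits less than the greedy bound. The upper
  inequality ensures that most words still have no conflict within
  their own cluster. The lower one ensures that the saved bits more
  than pay for keeping different clusters apart.
\end{remark}

\subsection{Products of Cones}

We now choose the books and cones at random, in such a way that heavy
conflicts are rare.

\begin{proposition}\label{prop:cones}
  The product of $n$ cones has an $n^{-(2-a_1)t}$-sieve, where
  $a_1=10^{-29}$.
\end{proposition}

\begin{IEEEproof}
  Let $\delta=10^{-12}$ and $\theta=\delta/100$. At every site, use the
  $\theta$-depth given, for $u\neq v$, by
  \[\phi(u,v)\eqdef\begin{cases}
  2\delta, & \text{if $u=h$,}\\
  \theta, & \text{if $v=h$,}\\
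  \delta, & \text{if one of $u,v$ is in $A$ and the other is in $B$,}\\
  2, & \text{if $u,v\in A$ or $u,v\in B$.}
  \end{cases}\]
  Let $X_\omega$ consist of the words with $d(\omega_i,x_i)\leq1$ for
  all $i$. Under $K(\cdot|\vx)$, the probability that
  $\vx\notin X_\omega$ is at most $n\Delta n^{-2}=o(1)$. The $i$th
  factor of $X_\omega$ is a cone if $\omega_i=h$. Otherwise it is a
  book, whose large part is the one of $A,B$ that does not contain
  $\omega_i$. Distances in these factors are the same as in the
  original cone.

  Set $\pi=n^{-2.04\delta t}$ and $p=n^{-(2-a)t}$, where
  $a=2.04\delta+\theta^2/2<10^{-11}$. Then
  $\pi p=n^{-(2-\theta^2/2)t}$. Let $\cR_\omega\subseteq X_\omega$ be
  independent random sets given by Proposition~\ref{prop:inner}, and
  form $\cR$ as in Lemma~\ref{lem:union}.

  For $\vx\in X_\omega$, let $D_\omega(\vx)$ be the number of words of
  $X_\omega$ that are heavy for $\vx$. The weights of the factors of
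  $X_\omega$ satisfy $\delta\psi_i(x_i)\leq\phi(\omega_i,x_i)$. So
  every heavy word has $\Phi\geq2.1\delta t$, and part 3) of
  Lemma~\ref{lem:centers} gives
  \[p\sum_{\omega:\,\vx\in X_\omega}K(\omega|\vx)D_\omega(\vx)
  \lesssim n^{(a-2.1\delta)t}\leq n^{-0.05\delta t}.\]
  It follows that the first term on the right of~\eqref{eq:union} is at
  least $(1-o(1))\pi p$.

  Now retain only the conflicts between words having the same number of
  hubs. This cannot decrease that term. In such a conflict, there is an
  $m\leq t$ such that $m$ sites of $I$ have $y_i=h$, and $m$ others
  have $x_i=h$. Thus,
  \[\Lambda\leq2\delta m+\theta m+\delta(2t-2m)\leq(2\delta+\theta)t.\]
  By Corollary~\ref{cor:hit},
  \[\Pr[\cR\cap N[\vx]\neq\varnothing]\lesssim
  \pi n^{(2\delta+3\theta)t}+\pi p\,n^{(2-\theta^2)t}
  =n^{-0.01\delta t}+n^{-\theta^2t/2}.\]
  So $\cR$ is a $\pi p$-sieve for the retained conflicts. Part 3) of
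  Lemma~\ref{lem:basic} restores all the conflicts, at the cost of a
  factor $n+1$ in the density. As $\theta^2/2=5a_1$ and $t\geq1/\eta$,
  we have $\pi p/(n+1)\geq n^{-(2-a_1)t}$, and part 1) of that lemma
  completes the proof.
\end{IEEEproof}

\subsection{Powers of $3$-Colorable Graphs}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:product}]
  Let $\theta=a_1/6$. Put $\phi(u,v)=\theta$ if $u$ and $v$ are
  adjacent, and $\phi(u,v)=d(u,v)$ otherwise. Since
  $d-1\leq\phi\leq d$, this is a $\theta$-depth on $G^n$. Let
  $X_\omega$ consist of the words with $d(\omega_i,x_i)\leq1$ for all
  $i$. Under $K(\cdot|\vx)$, the probability that $\vx\notin X_\omega$
  is at most $n\sum_{j\geq2}(\Delta/n)^j=o(1)$.

  The neighbors of $\omega_i$ use at most two colors. Map $\omega_i$ to
  the hub of a cone, and map the neighbors of these two colors
  injectively into $A$ and $B$, respectively. Adjacent vertices stay
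  adjacent, and the cone has diameter two, so no distance increases. By
  Proposition~\ref{prop:cones} and Lemma~\ref{lem:basic}, each
  $X_\omega$ has a $p$-sieve $\cR_\omega$ with
  \[p=n^{-(2-5\theta-\theta^2/2)t}\leq n^{-(2-a_1)t}.\]
  Take these sieves independent, and apply Lemma~\ref{lem:union} with
  $\pi=n^{-5\theta t}$. Every conflict has $\Lambda\leq2\theta t$, so
  Corollary~\ref{cor:hit} gives
  \begin{equation}\label{eq:outer}
    \Pr[\cR\cap N[\vx]\neq\varnothing]\lesssim n^{-\theta t}+n^{-\theta^2t/2}.
  \end{equation}
  By~\eqref{eq:union}, $\cR$ is a $\pi p$-sieve, where
  $\pi p=n^{-(2-\theta^2/2)t}$. We may assume $\eta\leq\theta^2/2$, and
  the theorem follows.
\end{IEEEproof}

\section{$t$-Edit-Correcting Codes}
\label{sec:edit}

To use Theorem~\ref{thm:product}, we cut a sequence into short pieces
and regard each piece as a vertex of an edit graph. Let
\[k\eqdef\ceil{3\log n}\qquad\text{and}\qquad\ell\eqdef2(2t+1)k.\]
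In this section, $X$ is the set of sequences in $\{0,1\}^n$ whose
substrings of length $k$ are all distinct. Two distinct members
conflict if their edit distance is at most $2t$. In a uniformly random
sequence, two given substrings of length $k$ agree with probability
$2^{-k}$, even if they overlap. Hence $\abs{X}\geq(1-1/n)2^n$.

For $\vx\in X$, let $\cW(\vx)$ be the set of its $n-\ell+1$ substrings
of length $\ell$. Given $W\subseteq\cW(\vx)$, cut $\vx$ at the midpoint
of the unique occurrence of each member of $W$. Denote the resulting
\emph{pieces} by $\vx^{(0)},\ldots,\vx^{(\abs{W})}$.

\begin{lemma}\label{lem:cut}
  If $\vx,\vy\in X$ conflict and $W\subseteq\cW(\vx)\cap\cW(\vy)$, then
  $\sum_i d_E(\vx^{(i)},\vy^{(i)})\leq2t$.
\end{lemma}

\begin{IEEEproof}
  As usual, $d_E(\vx,\vy)$ is the least cost of a monotone lattice path
  from $(0,0)$ to $(n,n)$. Horizontal and vertical steps cost $1$, and
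  the diagonal step into $(i,j)$ costs $0$ if $x_i=y_j$ and $1$
  otherwise. Fix a path of least cost.

  Consider a member of $W$, occurring as $\vx[i+1,i+\ell]$ and as
  $\vy[j+1,j+\ell]$. Divide each half of its occurrence in $\vx$ into
  $2t+1$ blocks of length $k$. In each half, some block is traversed by
  $k$ consecutive steps of cost zero, and so is matched to an equal
  substring of $\vy$. Since $\vy\in X$, that substring is the
  corresponding block of the occurrence in $\vy$. Thus the path visits
  points $(i+u,j+u)$ and $(i+u',j+u')$ with
  $0\leq u\leq\ell/2\leq u'\leq\ell$. The diagonal between them has
  cost zero, so by minimality the path follows it. In particular, the
  path visits $(i+\ell/2,j+\ell/2)$.

  This holds for every member of $W$. As the path is monotone, the cuts
  occur in the same order in $\vx$ and in $\vy$, and they split the
  path into alignments of corresponding pieces.
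\end{IEEEproof}

\begin{theorem}\label{thm:edit}
  There is an absolute constant $c>0$ such that, for every positive
  integer $t$ and all sufficiently large $n$, there is a binary
  $t$-edit-correcting code of length $n$ with redundancy at most
  \[(2-c)\,t\log n.\]
\end{theorem}

\begin{IEEEproof}
  Let $\eta$ be as in Theorem~\ref{thm:product}, and set
  $\theta=\eta/3$ and $c=\theta^2/3$. If $t<1/\eta$, then $ct<1$. In
  this range the claim follows from the known codes of redundancy
  $(2t-1)\log n+O(\log\log n)$; see~\cite[Theorem~1.1]{EnGad26} for
  $t\geq2$, and~\cite{Lev66} for $t=1$. From now on, assume
  $t\geq1/\eta$.

  The centers are the subsets $W$ of $\{0,1\}^\ell$. Given $\vx$, select
  each member of $\cW(\vx)$ independently with probability
  $\rho\eqdef n^{-\theta}$. That is,
  \[K(W|\vx)\eqdef\rho^{\abs{W}}(1-\rho)^{n-\ell+1-\abs{W}}\]
  if $W\subseteq\cW(\vx)$, and $K(W|\vx)\eqdef0$ otherwise. Let $X_W$
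  consist of the $\vx\in X$ such that $W\subseteq\cW(\vx)$ and all
  pieces have length at most $n^{2\theta}$. A longer piece requires at
  least $n^{2\theta}/2$ consecutive unselected substrings. So under
  $K(\cdot|\vx)$, the probability that $\vx\notin X_W$ is at most
  $n(1-\rho)^{n^{2\theta}/2}=o(1)$.

  Let $G=E_m$ with $m=\floor{n^{2\theta}}+2t$. This graph is
  $3$-colorable, and its maximum degree is $O(n^{2\theta})$, which is
  at most $n^\eta$ for large $n$. Map each $\vx\in X_W$ to its list of
  pieces, padded with empty sequences to length $n$. This is an
  injection into $G^n$, and by Lemma~\ref{lem:cut} it preserves
  conflicts. By Theorem~\ref{thm:product} and Lemma~\ref{lem:basic},
  each $X_W$ has a $p$-sieve $\cR_W$ with
  $p=n^{-(2-2\theta-\theta^2/2)t}$. Take these sieves independent, and
  apply Lemma~\ref{lem:union} with $\pi=n^{-2\theta t}$, so that
  $\pi p=n^{-(2-\theta^2/2)t}$.

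  Fix $\vx\in X$. We use~\eqref{eq:split}, with $\cP$ consisting of the
  pairs $(\vy,W)$ such that $\abs{W\setminus\cW(\vx)}<\theta t$. Let
  $\cN\eqdef\bigcup_{\vy\in N[\vx]}\cW(\vy)$. Every member of $\cN$ is
  within $2t$ edits of a substring of $\vx$ of length at most
  $\ell+2t$. Thus $\abs{\cN}\leq n^{1+o(1)}$. If $(\vy,W)\in\cP$ and
  $K(W|\vy)>0$, then $W$ is the union of $W_0=W\cap\cW(\vx)$ and fewer
  than $\theta t$ members of $\cN$. Also $K(W|\vy)\leq K(W_0|\vx)$,
  because $\rho\leq1/2$. The first term of~\eqref{eq:split} is
  therefore at most
  \[\pi(\abs{\cN}+1)^{\theta t}\sum_{W_0}K(W_0|\vx)\leq n^{-\theta t+o(1)}.\]

  For the second term, note that $\abs{N[\vx]}=O(n^{2t})$, and that
  $\abs{\cW(\vy)\setminus\cW(\vx)}\leq2t\ell$ for each
  $\vy\in N[\vx]$. Under $K(\cdot|\vy)$, the probability of selecting at
  least $\theta t$ of these substrings is at most
  $(2t\ell\rho)^{\theta t}=n^{-\theta^2t+o(1)}$. The second term is thus
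  at most
  \[\pi p\,n^{(2-\theta^2)t+o(1)}=n^{-\theta^2t/2+o(1)}.\]

  Both terms are $o(1)$, so by~\eqref{eq:union} $\cR$ is a
  $\pi p$-sieve in $X$. Lemma~\ref{lem:basic} now gives a
  $t$-edit-correcting code of size at least
  $(1-o(1))2^nn^{-(2-\theta^2/2)t}$. Since $c<\theta^2/2$, its
  redundancy is at most $(2-c)t\log n$ for large $n$.
\end{IEEEproof}

\section{$(0,t,1)_{\bL}$-Correcting Codes}
\label{sec:sets}

We turn to codes over sets. Here no indices are needed, because a
center itself puts the sequences of a codeword in order.

\begin{theorem}\label{thm:sets}
  There are absolute constants $c>0$ and $t_0$ with the following
  property. Fix $t\geq t_0$ and $0<\beta<1/2$, and let $M=2^{\beta L}$
  be sufficiently large. Then there is a code $\cS\subseteq\cX_M^L$
  that corrects $t$ edits, and hence is $(0,t,1)_{\bL}$-correcting,
  with redundancy at most
  \[(2-c)\,t\log M.\]
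\end{theorem}

\begin{IEEEproof}
  Take $t_0=1/\eta$, and let $c<\eta$ be as in
  Theorem~\ref{thm:edit}. Let $Y$ consist of the sets in $\cX_M^L$
  whose members are pairwise at edit distance more than $2t+2$. A
  uniformly random set lies outside $Y$ with probability
  $O(M^2L^{2t+2}2^{-L})$, which tends to zero since $\beta<1/2$.

  Say that distinct $S,S'\in Y$ conflict if there is a bijection
  between them whose total edit distance is at most $2t$. With $t$
  edits, the channel cannot merge two sequences of a set in $Y$. So two
  sets of $Y$ with a common output conflict, and it suffices to find a
  large code in the space $Y$.

  Put $n=M$ and $G=E_{2L}$, whose maximum degree is $O(\log M)$. We
  reuse $\theta$, $K$, $X_\omega$, $p$, and $\pi$ from the proof of
  Theorem~\ref{thm:product}. The centers are now the $M$-element sets
  $C$ of vertices of $G$. Let $\vx\in G^n$ be an ordering of $S\in Y$.
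  At most one ordering $\omega$ of $C$ satisfies $\vx\in X_\omega$,
  since the members of $S$ are more than two edits apart. If there is
  one, put $S$ in $Y_C$ and define $K(C|S)\eqdef K(\omega|\vx)$.
  Otherwise, define $K(C|S)\eqdef0$. These definitions do not depend on
  the ordering of $S$. Every $\omega$ with $\vx\in X_\omega$ has
  distinct entries, so
  \[\sum_CK(C|S)=\sum_{\omega:\,\vx\in X_\omega}K(\omega|\vx)=1-o(1).\]

  Fix an ordering $\omega$ of $C$. Each $S\in Y_C$ then has a unique
  ordering $\vx\in X_\omega$, which gives an injection
  $Y_C\to X_\omega$. Suppose $S,S'\in Y_C$ conflict, and let $\vx,\vy$
  be their images. If the bijection between them sends $x_i$ to $y_j$,
  then
  \[d_E(y_i,y_j)\leq d_E(y_i,x_i)+d_E(x_i,y_j)\leq2+2t,\]
  which forces $j=i$. Thus the injection preserves conflicts, and $Y_C$
  inherits a $p$-sieve from $X_\omega$. Take these sieves independent,
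  and combine them into $\cR$ by Lemma~\ref{lem:union}.

  Fix $S\in Y$ with an ordering $\vx$. Choose for each $S'\in N[S]$ an
  ordering $\vy\in N[\vx]$. Every $C$ with $K(C|S')>0$ then has an
  ordering $\omega$ such that $K(C|S')=K(\omega|\vy)$. Put $(S',C)$ in
  $\cP$ if $e(\vx,\vy,\omega)<\theta t$. An ordering determines its
  underlying set, so each of the two sums in~\eqref{eq:split} is at
  most the corresponding sum for $G^n$. These are the sums bounded
  in~\eqref{eq:outer}. Hence $\Pr[\cR\cap N[S]\neq\varnothing]=o(1)$,
  and $\cR$ is a $\pi p$-sieve in $Y$. As $\pi p\geq M^{-(2-\eta)t}$,
  Lemma~\ref{lem:basic} gives a code of redundancy at most
  $(2-c)t\log M$.
\end{IEEEproof}

We end with the questions that our argument leaves open. The first is
the true coefficient of $t\log n$ for large $t$, which we have only
placed between $1$ and $2-c$. The second is whether a constant-factor
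saving can be achieved with efficient encoding and decoding, since our
codes use exponentially many random centers. The third is whether
Theorem~\ref{thm:product} extends to graphs of any fixed chromatic
number, with a constant depending on that number. Such an extension
would cover arbitrary edits over the quaternary alphabet. A constant
valid for all graphs would imply more. Applied to complete graphs, it
would give codes correcting $t$ substitutions, over every fixed
alphabet, with $(2-c)t\log n$ redundant bits. For large alphabets, the
best coefficient known to us for that problem is
$2t-2$~\cite{Yekhanin26}, improving on~\cite{YekDum04}.

\end{document}
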